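# Hida theory on every Newton stratum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Hida theory for every Newton stratum of a compact Shimura variety of Hodge type. The derived coinvariants of $p$-adic functions on the Igusa variety, under the unipotent group of quasi-isogenies, lie in a single explicit degree and are dual to the $p$-adic étale cohomology of the Igusa tower. They are cofree over the Iwasawa algebra and satisfy a control theorem in every algebraic weight. This proves Howe's admissibility conjecture for these varieties. It also shows that the conjecture needs a derived formulation, because the underived coinvariants usually vanish. For Kottwitz's unitary varieties we prove that the derived space is nonzero on every stratum and that the associated Galois representations have the reducibility at $p$ prescribed by the stratum.

## 1. Introduction

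In [H1], Howe constructed an action of $\widehat{\mathbb G}_m$ on $p$-adic modular forms and observed that its coinvariants are Hida's ordinary forms. The action comes from a unipotent group of quasi-isogenies, and such a group acts on the Igusa variety over any Newton stratum. Howe conjectured [H2, Conjecture 8.2.1] that this gives a Hida theory on every stratum of a compact Shimura variety: the topological coinvariants of functions on the Igusa variety should form an admissible Banach representation.

**Previous results.** Howe proved the analogous statement for cusp forms on $\mathrm{GL}_2$, using $q$-expansions and Hida's finiteness theorem [H2]. Hida theory is known on the ordinary locus [Hi], and on the $\mu$-ordinary locus by Brasca–Rosso [BR] and Zhang [Zh]. Graham, van Hoften and Howe extended the action of [H1] to $\mu$-ordinary loci of Hodge type [GvHH]. On the basic stratum the Igusa variety is a profinite set and admissibility is elementary. To my knowledge, no general finiteness or control theorem was known for the strata between these extremes.

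### Setting

Fix a compact Shimura variety of Hodge type with group $G$, a prime $p>2$ of hyperspecial level, and a sufficiently small tame level $K^p$. Put $k=\overline{\mathbb F}_p$, $W=W(k)$ and $L=W[1/p]$. Write $\sigma$ for the Witt vector Frobenius.

Let $b\in G(L)$ represent a Newton stratum. Let $\nu_b$ be its Newton cocharacter and $J=G_b(\mathbb Q_p)\subset G(L)$ its $\sigma$-centralizer. Set
$$d=\sum_\alpha\langle\alpha,\nu_b\rangle,\qquad r=\sum_\alpha\bigl(1-\langle\alpha,\nu_b\rangle\bigr),$$
where $\alpha$ runs over the absolute roots with $\langle\alpha,\nu_b\rangle>0$. All terms are nonnegative.

Let $X$ be the perfect Igusa variety of level $K^p$ [CS, DvH]. It is affine of dimension $d$, and is a torsor over the perfection of a central leaf under a compact open subgroup $K_0\subset J$. For $K\subset K_0$ open, put $X_K=X/K$. The space of $p$-adic automorphic forms is
$$\mathbb V=W(\mathcal O(X)).$$
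It carries an action of $U\rtimes J$, where $U=\widetilde U_b$ is the unipotent formal group of quasi-isogenies.

Over $\Lambda=W/p^n$, let $D$ be the convolution algebra of continuous linear maps $\mathcal O(U)\to\Lambda$. A representation $V$ of $U$ is a $D$-module, and we put
$$H_i(U,V)=\operatorname{Tor}_i^D(\Lambda,V).$$
By the *topological coinvariants* we mean the largest Hausdorff quotient with trivial action, $\mathbb V_U=\varprojlim_n H_0(U,\mathbb V/p^n)$.

### Results

**Theorem A.** *We have $H_i(U,\mathbb V/p^n)=0$ for $i\ne r$. There is a canonical isomorphism*
$$H_r(U,\mathbb V/p^n)\cong\chi\otimes\varinjlim_K\operatorname{Hom}\bigl(H^d_c(X_K,\mathbb Z/p^n),\,W/p^n\bigr),$$
*equivariant for $J$ and the prime-to-$p$ Hecke operators. Here $\chi$ is a line, depending only on $U$, on which $J$ acts by a continuous $\mathbb Z_p^\times$-valued character.*

Define the *Hida space* of the stratum by
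$$\mathcal H=\mathcal H_{K^p}=\varprojlim_n H_r(U,\mathbb V/p^n)\otimes\chi^{-1}.$$

**Theorem B.** *For every open pro-$p$ subgroup $K\subset K_0$ there is a $K$-equivariant isomorphism*
$$\mathcal H\cong C(K,W)^{h},\qquad h=\dim H^d_c(X_K,\mathbb F_p)<\infty.$$
*Thus $\mathcal H[1/p]$ is an admissible unitary Banach representation of $J$. Moreover $\mathbb V_U=\mathcal H\otimes\chi$ if $r=0$, and $\mathbb V_U=0$ if $r>0$. In particular $\mathbb V_U[1/p]$ is always admissible.*

We have $r=0$ for ordinary and basic strata. But $r>0$ as soon as some root has slope strictly between $0$ and $1$, which already happens on $\mu$-ordinary strata. So $\mathcal H$ is the space that generalizes Hida's ordinary forms.

Let $z\in J$ be the central element acting as Frobenius (see §2). Let $\xi$ be an irreducible algebraic representation of $G_L$. The eigenvalues of $z$ on $\xi$ are powers of $p$. Let $p^a$ be the one with the largest exponent and $\xi_b$ its eigenspace, an irreducible algebraic representation of $J$. Put
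$$\Pi(\xi)=\varinjlim_{K,K^p}\operatorname{Hom}_K\bigl(\xi_b,\mathcal H_{K^p}[1/p]\bigr).$$
This is an admissible smooth representation of $J\times G(\mathbb A_f^p)$.

Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\overline L$. In the Grothendieck group of admissible representations, put
$$H_c(\xi)=\sum_i(-1)^i\Bigl[\varinjlim_{K,K^p}H^i_c(X_K,\mathcal L_\xi)\Bigr],$$
where $\mathcal L_\xi$ is the usual $\ell$-adic local system. The superscript "ord" denotes the part on which $z$ has $p$-adic valuation $a$.

**Theorem C (control).** *For every $\xi$,*
$$[\Pi(\xi)^\vee]=(-1)^d\,H_c(\xi)^{\rm ord}.$$
*The image of $\xi_b\otimes\Pi(\xi)^{K^p}$ is dense in $\mathcal H_{K^p}[1/p]$.*

For Kottwitz's unitary varieties in the setting of [S1], recalled in §8, we have $G(\mathbb Q_p)=\mathbb Q_p^\times\times\mathrm{GL}_N(F_w)$. The group $J$ is an inner form of $\mathbb Q_p^\times\times\prod_{i=1}^t\mathrm{GL}_{N_i}(F_w)$.

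**Theorem D.** *For these varieties and every $b$:*

1. *$\mathcal H_{K^p}\neq0$ for small $K^p$.*
2. *Every spherical Hecke eigensystem in $H^d_c(X_K,k)$ lifts to an automorphic representation $\pi$ of trivial weight such that $\rho_\pi|_{G_{F_w}}$ preserves a flag with graded pieces of dimensions $N_1,\dots,N_t$, in some order.*

In particular, an eigensystem whose residual Galois representation is irreducible at $w$ can occur only on the basic stratum.

We do not treat noncompact varieties. Theorem C determines $\Pi(\xi)$ up to semisimplification, and nonvanishing is proved only in the setting of Theorem D.

**Sources of ideas.** For modular curves, the relation between ordinary forms and the Cartier operator on Igusa curves is classical; see [Cai]. The colimit over traces in §3 is analogous to Emerton's ordinary parts [Em]. The trace formula of §6 uses the contracting operators of Dwork, Monsky [Mo] and Anderson [An]. Takata [Ta] proved a $p^n$-torsion trace formula for correspondences under different hypotheses.

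## 2. Igusa varieties

Groups act on the left, and tensor products without a subscript are over $\Lambda$. Perfect objects over $k$ lift uniquely to $\Lambda$ by Witt vectors, and we keep the same notation for the lifts. Thus $X(S)=X(S/p)$ for a $\Lambda$-algebra $S$, and likewise for $U$.

We use the following known facts.

**(G1)** Each $X_K$ is the perfection of a smooth affine $k$-scheme of pure dimension $d$. The transition maps in $K$ and $K^p$ are finite étale. For affineness, note that $X$ depends only on the class of $b$, that the stratum contains a leaf which is an Ekedahl–Oort stratum [SZ], and that these strata are affine in the compact case [GK].

**(G2)** A point of $X$ gives an abelian scheme up to isogeny, with a quasi-isogeny from its $p$-divisible group to a fixed one, $\mathbb X$. The group $U$ is a closed subgroup of the self-quasi-isogenies of $\mathbb X$ and acts by composition. For $x\in X(k)$, the orbit map identifies
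$$U\cong\operatorname{Spf}k[[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}]]$$
with the completion of $X$ at $x$. See [Kim] and [DvH, §§4–5].

**(G3)** The group $U$ is an iterated central extension of universal covers $\widetilde\Sigma=\varprojlim_p\Sigma$ of connected isoclinic $p$-divisible groups. The extensions split as formal schemes. The dimensions of the groups $\Sigma$ add up to $d$ and their heights add up to $d+r$. This is the Baker–Campbell–Hausdorff description of $U$ in the same references.

**(G4)** For a suitable $s>0$, the element $z=(s\nu_b)(p)^{\pm1}$ is central in $J$. With the right sign, a positive power of $z$ acts on any given $X_K$ as the Frobenius endomorphism of a model over a finite field [KS, §6].

**(G5)** Suppose $g\in J\times G(\mathbb A_f^p)$ fixes a $k$-point of $X_\infty=\varprojlim_{K^p}X$. Then $g$ comes from a tensor-preserving self-quasi-isogeny of an abelian variety. By [Ki, Theorem 2.2.3 and Corollary 2.3.5], the components $g_p$ and $g_\ell$ are geometrically conjugate to a common element of $G(\mathbb Q)$. Hence they have the same trace on every algebraic representation.

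**Lemma 2.1.** *If $x,x'\in X(S)$ agree on $S_{\rm red}$, then $x'=ux$ for a unique $u\in U(S)$.*

*Proof.* We may assume $pS=0$. The leaf is of finite type, so the two abelian schemes agree modulo a nilpotent ideal. By rigidity, the identity lifts to a unique quasi-isogeny between them. Comparing trivializations gives a self-quasi-isogeny $u$ of $\mathbb X_S$, which is the only possible solution.

The conditions $u\in U(S)$ and $ux=x'$ are closed, and it suffices to check them on the universal pair. Choose étale coordinates locally on the leaf. The universal pair then lives over the rings
$$\mathcal O(X')[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}]/(t_1^j,\dots,t_d^j),$$
with $X'\subset X$ affine open. Each such ring injects into the product of its fibres over $X'(k)$. On those fibres the conditions hold by (G2). ∎

## 3. Top forms and étale cohomology

We use the standard properties of coherent duality, traces and residues from [RD], including Deligne's appendix.

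Let $Y$ be the perfection of a smooth affine $k$-scheme of pure dimension $d$, and put $B_Y=W_n(\mathcal O(Y))$. A *model* of $Y$ is a smooth $\Lambda$-subalgebra $A\subset B_Y$ such that $A/p\to\mathcal O(Y)$ is the perfection map.

Models exist. Lift a smooth scheme with perfection $Y$ to a smooth $\Lambda$-algebra $A$, and lift $A\to\mathcal O(Y)$ to $B_Y$ by smoothness. This map is faithfully flat, since it is so modulo $p$.

An inclusion of models is finite flat: modulo $p$ it is a finite surjection of smooth schemes of the same dimension. A finite étale cover of $Y$ lifts uniquely to any model.

If $x\in A$ has reduction $\bar x$, then $[\bar x]^{p^m}=x^{p^m}$ for $m\ge n-1$. Teichmüller expansions therefore give:

**(3.1)** Given $f\in B_Y$ and $e\geq0$, for all large $m$ the element $\sigma^mf$ is a linear combination of $p^e$-th powers of elements of $A$.

In particular, for any models $A,A'$ we have $\sigma^mA'\subset A$ for large $m$. Write $\omega_A=\Omega^d_{A/\Lambda}$ and define the filtered colimit
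$$\mathcal T(Y)=\varinjlim_A\omega_A$$
along the traces $\omega_A\to\omega_{A'}$ for $A'\subset A$. It is flat over $\Lambda$, hence free, and its formation commutes with reduction in $n$.

More generally, let $\mathcal V$ be a local system of finite free $\Lambda$-modules, trivialized by a finite étale cover. Let $\mathcal E_A$ be the projective $A$-module of sections of $\mathcal V\otimes\mathcal O$, and put $\mathcal T(Y,\mathcal V)=\varinjlim_A\omega_A\otimes_A\mathcal E_A$. Pullback and trace of forms define maps $c^*$ and $c_*$ for every finite étale map $c$.

**Proposition 3.2.** *We have $H^i_c(Y,\mathbb Z/p^n)=0$ for $i\ne d$. The group $H^d_c(Y,\mathbb Z/p^n)$ is finite free over $\mathbb Z/p^n$, and canonically*
$$\mathcal T(Y)\cong\operatorname{Hom}\bigl(H^d_c(Y,\mathbb Z/p^n),\Lambda\bigr).$$
*Pullback along a finite étale cover corresponds to the dual of the étale trace.*

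*Proof.* Choose a compactification $j:\operatorname{Spec}A\to\overline Y$ over $\Lambda$, with boundary ideal $I$. Since $\Lambda$ is self-injective, coherent duality and Deligne's formula give
$$\varinjlim_m H^i(\overline Y,I^m)^\vee=H^{d-i}(\operatorname{Spec}A,\omega_A).\tag{3.3}$$
The maps $j_!\mathbb Z/p^n\to I^m$ thus define a pairing of $\omega_A$ with $H^d_c(Y,\mathbb Z/p^n)$. It is independent of $\overline Y$, and pullbacks are adjoint to traces. So it induces the required natural map on $\mathcal T(Y)$, compatibly with reduction in $n$.

Suppose $n=1$. Frobenius $F$ splits the finite-dimensional space $H^i(\overline Y,I^m)$ into a bijective part and a nilpotent part. The Artin–Schreier sequence
$$0\to j_!\mathbb F_p\to I^m\xrightarrow{1-F}I^m\to0$$
identifies the bijective part with $H^i_c(Y,\mathbb F_p)\otimes_{\mathbb F_p} k$ for every $m\geq1$. For $i\ne d$ the right side of (3.3) is zero, which proves the vanishing.

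For $i=d$, the transpose of $F$ is the trace of Frobenius, that is, the Cartier operator $C$. Hence $\omega_A\to H^d_c(Y,k)^\vee$ is surjective, and its kernel consists of the elements killed by a power of $C$. Since $\mathcal T(Y)=\varinjlim_C\omega_A$, this proves the case $n=1$.

Vanishing and freeness for general $n$ follow by dévissage. Our map is then a map of free $\Lambda$-modules that is an isomorphism modulo $p$. ∎

## 4. A homology computation

Put $E=E_U=H^d_{(t_1,\dots,t_d)}(\mathcal O(U))$, the top local cohomology of $\mathcal O(U)$ over $\Lambda$. It carries commuting left and right translation actions. We take homology for the left action.

**Proposition 4.1.** *We have $H_i(U,E)=0$ for $i\ne r$, and $\chi:=H_r(U,E)$ is free of rank one. Right translation by $U$ acts trivially on $\chi$. Conjugation by $J$ acts through a smooth character with values in $(\mathbb Z/p^n)^\times$.*

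*Proof.* Both $D$ and $E$ are flat over $\Lambda$ and commute with reduction modulo $p$. So the first sentence may be proved over $k$, and the lines $\chi$ are then compatible as $n$ varies.

*Step 1: the commutative case.* Let $Z=\widetilde\Sigma$ with $\Sigma$ connected and isoclinic, and put $e=\dim\Sigma^\vee$. For $m\in\mathbb Z$ let $Z_m=p^{-m}T_p\Sigma$, so that $Z/Z_m\cong\Sigma$.

By Cartier duality, $D_m=\mathcal O(Z_m)^*$ is isomorphic to $\mathcal O(\Sigma^\vee)$. The inclusion $D_{m-1}\subset D_m$ is the finite flat map $[p]^*$, and $D_Z=\bigcup_mD_m$. Let $I_m\subset D_m$ be the augmentation ideal.

Let $E_m$ be the top local cohomology of $\mathcal O(Z/Z_m)$. Then $E_Z=\varinjlim_{m\to-\infty}E_m$. Local duality and an invariant volume form on $Z/Z_m$ identify $E_m$ with the distributions on that group, so
$$E_m\cong D_Z/I_mD_Z.$$
By flat descent, $E_m$ is the submodule of $E_{m-1}$ killed by $I_m$.

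If $\Sigma$ is multiplicative, then $e=0$ and $I_m=(1-\epsilon_m)$ for an idempotent $\epsilon_m$. Each $E_m$ is projective, and $E_m=\epsilon_mE_{m-1}$. Hence $k\otimes^{\mathbf L}_{D_Z}E_m=k$, and the transition maps are isomorphisms.

Otherwise $D_m=k[[y_1,\dots,y_e]]$. Let $y'$ be coordinates on $D_{m-1}$. Since $[p]$ has zero differential, $y'=\beta y$ for a matrix $\beta$ with entries in $I_m$. The socle of the complete intersection $D_m/(y')$ is generated by $\det\beta$. By flatness of $D_Z$, the inclusion $E_m\to E_{m-1}$ is therefore multiplication by $\det\beta$, up to an automorphism of $E_m$.

On Koszul resolutions, multiplication by $\det\beta$ lifts to $\bigwedge^{e-i}\beta$ in homological degree $i$. After tensoring with $k$, the differentials vanish. The transition map is then zero for $i<e$ and bijective for $i=e$.

In both cases we obtain $k\otimes^{\mathbf L}_{D_Z}E_Z\cong k[e]$.

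*Step 2: central extensions.* Let $1\to Z\to U\to U'\to1$ be as in (G3), and write $U=Z\times U'$ as a formal scheme. Exhaust $U'$ by affine closed subschemes $U'_j$. Then
$$D_U=\varinjlim_{m,j}\operatorname{Hom}_k(\mathcal O(U'_j),D_m).$$
Each term is a product of copies of $D_m$. As $k$ is a perfect $D_m$-module, $k\otimes^{\mathbf L}_{D_m}-$ commutes with products. It follows that $k\otimes_{D_Z}^{\mathbf L}D_U=D_{U'}$, which gives a spectral sequence
$$H_i(U',H_j(Z,E_U))\Rightarrow H_{i+j}(U,E_U).$$

We have $E_U=E_Z\otimes E_{U'}$. By Step 1, $H_j(Z,E_U)$ is $E_{U'}$ for $j=e$ and zero otherwise.

We check that the induced action on $E_{U'}$ is translation. Left translation by $u\in U(S)$ has the form $(\zeta,v)\mapsto(\zeta\,c(u,v),\bar uv)$. The module $E_{U'}$ is a union of $\mathcal O(U'_j)$-modules. On each of them, $c(u,v)$ is a point of $Z$ over $S\otimes\mathcal O(U'_j)$. Such a point acts trivially on $Z$-homology, because the commutative algebra $D_Z$ acts on $\operatorname{Tor}^{D_Z}(k,-)$ through its augmentation. Only translation by $\bar u$ remains.

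Induction now proves the first sentence, since the integers $e$ add up to $r$.

*Step 3: the two actions on $\chi$.* Return to $\Lambda$. Right translation acts on $\chi$ through a unit $\delta\in\mathcal O(U)$ with $\delta(1)=1$. The map $\sigma$ is a semilinear automorphism of the Hopf algebra $\mathcal O(U)$, so $\sigma(\delta)=\delta$ by transport of structure. Since $\mathcal O(U)/p$ is a domain, $\mathcal O(U)^{\sigma=1}=\mathbb Z/p^n$. Hence $\delta=1$.

Likewise $J$ commutes with $\sigma$, so it acts through $(\mathbb Z/p^n)^\times$. This character is smooth because, for every $m\geq 1$, the $m$-th powers in $J$ contain a neighbourhood of $1$. ∎

## 5. Proofs of Theorems A and B

Put $B=\mathbb V/p^n$ and $B_K=B_{X_K}$. A model $A$ of $X_K$ determines finite étale $A$-algebras $A_{K'}$ for $K'\subset K$. Put $\mathcal A=\bigcup_{K'}A_{K'}$.

Then $B=\mathcal A\otimes_AB_K$, so $\mathcal A\to B$ is faithfully flat and a universal homeomorphism. The collection of these algebras $\mathcal A$ is stable under $J$, and
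$$\mathcal T(X):=\varinjlim_K\mathcal T(X_K)=\varinjlim_{\mathcal A}\omega_{\mathcal A}.$$
By (3.1), the algebras $\sigma^m\mathcal A$ are cofinal for any fixed $\mathcal A$.

The idea is to write $B$ as a colimit of twisted forms of $E$.

### Proof of Theorem A

Let $I$ be the kernel of multiplication $A\otimes B\to B$. It cuts out a section of a smooth $B$-scheme of relative dimension $d$. Define
$$Q_{\mathcal A}=H^d_I(A\otimes B).$$
The infinitesimal neighbourhoods of this section do not change when $A$ is replaced by $A_{K'}$. So $Q_{\mathcal A}$ depends only on $\mathcal A$, and it is an $\mathcal A$-module through the first factor.

The group $U$ acts on the second factor. It preserves the closed set $V(I)$, because its points are trivial on reduced rings. Thus $U$ acts $\mathcal A$-linearly on $Q_{\mathcal A}$.

For $\mathcal A'\subset\mathcal A$, flat base change gives $Q_{\mathcal A}=\mathcal A\otimes_{\mathcal A'}Q_{\mathcal A'}$. We therefore have maps
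$$\operatorname{tr}\otimes1:\ \omega_{\mathcal A}\otimes_{\mathcal A}Q_{\mathcal A}\to\omega_{\mathcal A'}\otimes_{\mathcal A'}Q_{\mathcal A'}.$$

**Lemma 5.1.** *The residue relative to $B$ induces a $U$-equivariant isomorphism*
$$\varinjlim_{\mathcal A}\ \omega_{\mathcal A}\otimes_{\mathcal A}Q_{\mathcal A}\xrightarrow{\ \sim\ }B.$$

*Proof.* Residues commute with traces, so the map is defined. They commute with base change, so it is equivariant. Local duality along the section gives
$$\omega_A\otimes_AQ_{\mathcal A}=\varinjlim_j\operatorname{Hom}_B\bigl((A\otimes B)/I^j,B\bigr).$$
The right side is the module of differential operators $P:A\to B$. The residue is $P\mapsto P(1)$, and the transition maps restrict operators to smaller models. Surjectivity is clear.

The two maps $A\to(A\otimes B)/I^j$ agree modulo a nilpotent ideal, and $p$ is nilpotent. Hence they agree on $p^e$-th powers for large $e$. By (3.1), they agree on $\sigma^mA$ for large $m$. So every $P$ restricts to multiplication by $P(1)$ on a small enough model. This proves injectivity. ∎

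**Lemma 5.2.** *We have $H_i(U,Q_{\mathcal A})=0$ for $i\ne r$. There is a canonical isomorphism $H_r(U,Q_{\mathcal A})\cong\mathcal A\otimes\chi$, compatible with change of $\mathcal A$.*

*Proof.* We have $B\otimes_{\mathcal A}Q_{\mathcal A}=H^d_I(B_K\otimes B)$. This depends only on the completion along $I$, since $I$ is locally generated by $d$ elements.

That completion classifies pairs $(\bar x,x')\in X_K(S)\times X(S)$ that agree in $X_K(S_{\rm red})$. As $X\to X_K$ is pro-étale, these are the same as pairs $(x,x')\in X(S)^2$ that agree on $S_{\rm red}$. By Lemma 2.1, the map $(x,u)\mapsto(x,ux)$ identifies the completion with $X\times U$. The action on $x'$ becomes left translation on $u$. Hence
$$B\otimes_{\mathcal A}Q_{\mathcal A}\cong B\otimes E,\tag{5.3}$$
where $U$ acts trivially on both displayed copies of $B$.

Faithful flatness and Proposition 4.1 give the vanishing, together with an isomorphism
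$$B\otimes_{\mathcal A}H_r(U,Q_{\mathcal A})\cong B\otimes\chi.$$

It remains to descend this to $\mathcal A$. Let $S=B\otimes_{\mathcal A}B$. Its two points $x_1,x_2\in X(S)$ agree on $S_{\rm red}$, so $x_2=vx_1$ with $v\in U(S)$. The two pullbacks of (5.3) come from the orbit maps $u\mapsto ux_1$ and $u\mapsto uvx_1$. They differ by right translation by $v$, which acts trivially on $S\otimes\chi$ by Proposition 4.1. So the isomorphism descends.

Compatibility with change of $\mathcal A$ can be checked after tensoring with $B$, where it is clear from (5.3). ∎

Homology commutes with filtered colimits, and $\omega_{\mathcal A}$ is flat over $\mathcal A$. The two lemmas therefore give $H_i(U,B)=0$ for $i\neq r$, and
$$H_r(U,B)=\varinjlim_{\mathcal A}\omega_{\mathcal A}\otimes\chi=\mathcal T(X)\otimes\chi.\tag{5.4}$$
Every step is natural for isomorphisms of the pair $(X,U)$, for pullback to smaller $K^p$, and for reduction in $n$. This gives equivariance. Proposition 3.2 completes the proof of Theorem A. ∎

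### Proof of Theorem B

By (5.4), $\mathcal H$ is $p$-adically complete and torsion free, with $\mathcal H/p^n=\mathcal T(X)$. Galois descent for the covers $A\to A_{K'}$ gives
$$\mathcal T(X)^K=\mathcal T(X_K),\qquad H^1(K,\mathcal T(X))=0.$$

A smooth mod $p$ representation of a pro-$p$ group with vanishing $H^1$ is injective, and is the injective envelope of its invariants. By Proposition 3.2, we get $\mathcal H/p\cong C(K,k)^h$.

Lift evaluation at $1\in K$ to a $W$-linear map $\mathcal H\to W^h$. The resulting equivariant map $\mathcal H\to C(K,W)^h$ is an isomorphism modulo $p$, hence an isomorphism. The statements about $\mathbb V_U$ are Theorem A in degree zero. ∎

Galois descent also gives $(\mathcal H_{K'^p}/p^n)^{K^p}=\mathcal H_{K^p}/p^n$ for $K'^p$ normal in $K^p$. So one gets the same spaces by working at infinite tame level and then taking $K^p$-invariants, as in [H2].

## 6. A trace formula modulo $p^n$

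Let $Y$ and $\mathcal V$ be as in §3. Let $\Phi$ be the Frobenius endomorphism of a model of $Y$ over $\mathbb F_q$, and fix an isomorphism $\mathcal V\cong\Phi^*\mathcal V$. Let $c_1,c_2:Y'\to Y$ be finite étale, and let $u:c_2^*\mathcal V\to c_1^*\mathcal V$ be a morphism. Put $T=c_{1*}\,u\,c_2^*$.

**Theorem 6.1.** *The $\Lambda$-module $\mathcal T(Y,\mathcal V)$ is finite free. For all sufficiently divisible $m>0$,*
$$\operatorname{tr}\bigl(\Phi_*^mT\mid\mathcal T(Y,\mathcal V)\bigr)=(-1)^d\sum_{\substack{y'\in Y'(k)\\ \Phi^mc_1(y')=c_2(y')}}\operatorname{tr}(u_{y'}).$$
*Here $u_{y'}$ is viewed as an endomorphism of $\mathcal V_{c_2(y')}$ using $\mathcal V\cong\Phi^*\mathcal V$.*

*Proof. Step 1: models.* Choose a model $A$ of $Y$. Let $A'$ be the model of $Y'$ that is étale over $A$ through $c_2$.

Take a Noether normalization of $A/p$ and raise its coordinates to the power $p^{n-1}$. Their Teichmüller lifts $x_i$ lie in $A$, and $A$ is finite flat over $R=\Lambda[x_1,\dots,x_d]$.

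On any finite subset of $B_Y$, a sufficiently divisible power of $\Phi^*$ agrees with a power of $\sigma$. By (3.1), after replacing $\Phi$ and $q$ by powers, we may assume
$$\Phi^*A\subset A,\qquad d\Phi=0,\qquad\Phi^*x_i=x_i^q.$$
Composing $c_1$ with a power of $\Phi$, we may also assume $c_1^*A\subset A'$. This map is finite flat. We prove the formula for all large $m$.

Put $\mathcal E=\mathcal E_A$ and $M=\omega_A\otimes_A\mathcal E$. Let $\psi:M\to M$ be the trace along $\Phi$. Then $\mathcal T(Y,\mathcal V)=\varinjlim_\psi M$. For $f\in\operatorname{Hom}_{A'}(c_2^*\mathcal E,c_1^*\mathcal E)$, define
$$T_f=\operatorname{tr}_{c_1}\circ f\circ c_2^*:M\to M.$$
The operators $\psi$ and $T_u$ induce $\Phi_*$ and $T$ on $\mathcal T(Y,\mathcal V)$.

*Step 2: contracting operators.* The $R$-module $M$ is finite projective, hence free by Quillen–Suslin modulo $p$. Choose a basis, and let $M_{\le j}$ consist of the elements whose coordinates have degree at most $j$.

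Call a $\Lambda$-linear map between such modules *bounded* if it sends degree $\leq j$ to degree $\leq j+O(1)$. Call it *contracting* if it sends degree $\leq j$ to degree $\le j/2+O(1)$. The trace of a contracting endomorphism on $M_{\le j}$ is independent of large $j$; denote it by $\operatorname{Tr}$. If $S$ is bounded and $\Theta$ is contracting, then both composites are contracting, and the identity for finite matrices gives
$$\operatorname{Tr}(S\Theta)=\operatorname{Tr}(\Theta S).\tag{6.2}$$

Since $\psi(x_i^qv)=x_i\psi(v)$, we have $\psi M_{\le j}\subset M_{\le j/q+O(1)}$. We also have $T_fM_{\le j}\subset M_{\le Cj+O_f(1)}$, with $C$ independent of $f$. To see this, view $\omega_{A'}\otimes_{A'} c_1^*\mathcal E$ as a free $R$-module through $c_1$, and let $C$ bound the degree shifts of multiplication by the $c_2^*x_i$. So $\psi^mT_f$ is contracting for every $f$ once $q^m\ge2C$.

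Fitting's lemma gives $M=M^{\rm o}\oplus M^{\rm nil}$, where $\psi$ is bijective on the finite free module $M^{\rm o}$ and locally nilpotent on $M^{\rm nil}$. Thus $M^{\rm o}\cong\mathcal T(Y,\mathcal V)$.

As $\psi$ preserves $M_{\le j}$ for large $j$, a single $M_{\le j_0}\supset M^{\rm o}$ computes $\operatorname{Tr}(\psi^mT_u)$ for all large $m$. For large $m$, the operator $\psi^mT_u$ maps $M_{\le j_0}$ into $M^{\rm o}$. Hence $\operatorname{Tr}(\psi^mT_u)$ is the left side of the theorem.

*Step 3: localization at fixed points.* Fix such an $m\ge1$. Put $c=\Phi^mc_1$ and $\Theta_f=\psi^mT_f$. Let $\mathfrak a\subset A'$ be generated by the elements $c^*g-c_2^*g$ for $g\in A$.

Since $dc=0$ and $c_2$ is étale, $A'/\mathfrak a$ is étale over $\Lambda$. So it is a finite product of copies of $\Lambda$, indexed by the fixed points $y'$, which we now regard as $\Lambda$-points. We claim that for every $f$,
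$$\operatorname{Tr}\Theta_f=(-1)^d\sum_{y'}\operatorname{tr}f(y').\tag{6.3}$$

We have $\Theta_{(c^*g-c_2^*g)f}=g\Theta_f-\Theta_fg$. By (6.2), $\operatorname{Tr}\Theta_f$ depends only on $f$ modulo $\mathfrak a$. By linearity, it now suffices to fix $y'$ and prove (6.3) for all products $hf$, where $h\in A'$ is one function that is a unit at $y'$ and zero at the other fixed points.

*Step 4: a Koszul complex.* Let $y=c(y')=c_2(y')$. By prime avoidance, choose $t_1,\dots,t_d\in A$ that generate the ideal of $y$ locally at $y$ and have a finite common zero set. The cochain Koszul complex $\mathrm{Kos}(t;M)$ has cohomology only in degree $d$, where it is the finite free $\Lambda$-module $M/tM$.

Put $t'=c^*t$ and $t''=c_2^*t$. Near $y'$, the $t''_i$ generate the ideal of $y'$, and the $t'_i$ lie in its square. So locally $t'=\beta t''$ for a matrix $\beta$ with $\beta(y')=0$. Clearing denominators gives a global map of complexes
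$$h\,{\textstyle\bigwedge}^\bullet\beta:\ \mathrm{Kos}(t'';A')\to\mathrm{Kos}(t';A'),$$
with $h$ a unit at $y'$. After multiplying by a further function, we may assume that this map vanishes on all local factors of $A'/\mathfrak a$ and $A'/(t'')$ other than those at $y'$.

Compose $c_2^*$, this map tensored with $f$, and $\operatorname{tr}_c$. We obtain a contracting endomorphism $\Theta^\bullet$ of $\mathrm{Kos}(t;M)$ with $\Theta^0=\Theta_{hf}$. For $i>0$, the matrix entries of $\Theta^i$ are operators $\Theta_{f'}$ with $f'$ zero at every fixed point. By Step 3, $\operatorname{Tr}\Theta^i=0$ for $i>0$.

We next show that
$$\sum_i(-1)^i\operatorname{Tr}\Theta^i=(-1)^d\operatorname{tr}(\Theta^d\mid M/tM).\tag{6.4}$$
The Koszul differential $\partial$ is $R$-linear, and the Rees ring of $R$ is noetherian. So every boundary of degree $\le j$ has a preimage of degree $\le j+O(1)$. Let $\pi$ be the projection to $M/tM$ and $\iota$ a $\Lambda$-linear section. Descending induction on the terms of the complex, using monomial bases, gives a bounded homotopy $s$ with $1-\iota\pi=\partial s+s\partial$. Multiply by $\Theta^\bullet$ and take alternating traces. The right side contributes zero by (6.2), which proves (6.4).

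*Step 5: the local term.* The map induced by $\Theta^d$ on $M/tM$ kills every local factor except the one at $y$. The residue symbol with denominator $t$ identifies that factor with $\mathcal V_y$.

Residues are unchanged by étale pullback at $y'$. They also satisfy [RD, III.9]
$$\operatorname{Res}\begin{bmatrix}\det\beta\cdot\eta\\ t'\end{bmatrix}=\operatorname{Res}\begin{bmatrix}\eta\\ t''\end{bmatrix},\qquad\operatorname{Res}\begin{bmatrix}\operatorname{tr}_c\eta\\ t\end{bmatrix}=\operatorname{Res}\begin{bmatrix}\eta\\ t'\end{bmatrix},$$
where the first identity is taken locally at $y'$. So the induced endomorphism of $\mathcal V_y$ is $h(y')f(y')$. By (6.4),
$$\operatorname{Tr}\Theta_{hf}=(-1)^dh(y')\operatorname{tr}f(y').$$
This proves (6.3). Taking $f=u$ proves the theorem. ∎

## 7. Proof of Theorem C

Fix $\mathbf K=KK^p$ with $K\subset K_0$ pro-$p$, and put $Y=X_\infty/\mathbf K$. For $g\in J\times G(\mathbb A_f^p)$, let $T=[\mathbf Kg\mathbf K]$. The associated correspondence is
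$$Y'=X_\infty/(\mathbf K\cap g^{-1}\mathbf Kg),$$
with $c_2$ the projection and $c_1$ induced by $g$.

Let $\mathrm{Fix}_m$ be the set of $y'\in Y'(k)$ with $z^mc_1(y')=c_2(y')$. A lift of such a point to $X_\infty$ is fixed by an element $\gamma(y')\in z^m\mathbf Kg$. All limits below are $p$-adic and are taken along $m=j!$ as $j\to\infty$.

**The $p$-adic side.** Choose a $K$-stable lattice $V\subset\xi_b^\vee$, and an integer $e$ with $p^eg_pV\subset V$. By Theorem B, $(V\otimes_W\mathcal H)^K$ is a lattice in $\Pi(\xi)^{\mathbf K}$, with reduction
$$(V\otimes_W\mathcal H/p^n)^K=\mathcal T(Y,\mathcal V).$$
Here $\mathcal V$ is the local system attached to $V/p^n$.

The operator $p^az$ acts trivially on $V$. It therefore acts invertibly on this lattice, and its reduction is $z_*$. By (G4) we may apply Theorem 6.1 to $p^eT$ for every $n$. This gives
$$p^{am}\Bigl((-1)^d\operatorname{tr}\bigl(z^mT\mid\Pi(\xi)\bigr)-\sum_{y'\in\mathrm{Fix}_m}\operatorname{tr}\bigl(\gamma(y')_p\mid\xi_b^\vee\bigr)\Bigr)\longrightarrow0.\tag{7.1}$$

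**The $\ell$-adic side.** The Fujiwara–Varshavsky trace formula [Va] says that, after twisting by a large power of Frobenius, the trace of a finite correspondence on compactly supported cohomology is the sum of its traces on the stalks at the fixed points. Applied to the transpose of $z^mT$, it gives
$$\operatorname{tr}\bigl(z^mT\mid H_c(\xi)^\vee\bigr)=\sum_{y'\in\mathrm{Fix}_m}\operatorname{tr}\bigl(\gamma(y')_\ell\mid\xi^\vee\bigr).\tag{7.2}$$
By (G5), we may replace $\gamma(y')_\ell$ by $\gamma(y')_p$.

**Comparison.** On $\xi^\vee$, the operator $p^{am}z^m$ converges to the projector onto $\xi_b^\vee$. The elements $z^{-m}\gamma(y')_p$ lie in the compact set $Kg_p$. So the local terms in (7.1) and (7.2), multiplied by $p^{am}$, differ by amounts tending uniformly to zero. By the ultrametric inequality, the same holds for their sums.

Put $\Delta=H_c(\xi)^\vee-(-1)^d[\Pi(\xi)]$, and let $\Delta_\lambda$ be the part on which $z$ acts by $\lambda$. At level $\mathbf K$, only finitely many $\lambda$ occur. Applying the above to $z^iT$ gives
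$$\sum_\lambda\lambda^i\,(p^a\lambda)^m\operatorname{tr}(T\mid\Delta_\lambda)\longrightarrow0\qquad\text{for every }i\ge0.$$
Inverting a Vandermonde matrix shows that each $(p^a\lambda)^m\operatorname{tr}(T\mid\Delta_\lambda)$ tends to zero. Hence $\operatorname{tr}(T\mid\Delta_\lambda)=0$ whenever $p^a\lambda$ is a unit.

This holds for all $T$ and all small $\mathbf K$. By linear independence of characters, $\Delta_\lambda=0$ for these $\lambda$. All eigenvalues of $p^az$ on $\Pi(\xi)$ are units, so dualizing gives the identity in Theorem C.

For density, Theorem B reduces us to $C(K,L)$. There the image consists of the functions that are locally matrix coefficients of $\xi_b$. At each point of $K$ some matrix coefficient is nonzero, so these functions uniformly approximate every continuous function. ∎

## 8. Kottwitz's unitary varieties

We use the Shimura varieties of [S1]. The group $G$ is the unitary similitude group of a division algebra of degree $N$ over a CM field $F$, with no restriction on the signatures. The field $F$ contains an imaginary quadratic field in which $p$ splits, $p$ is inert in $F^+$, and the algebra splits at $w\mid p$. We need three known results.

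**(K1)** By [S1, Theorem 6.7], $H_c(\xi)=\mathrm{Red}_b\,H(\mathrm{Sh},\mathcal L_\xi)$, where $H(\mathrm{Sh},\mathcal L_\xi)$ is the alternating sum of the cohomology of the Shimura variety and
$$\mathrm{Red}_b(\pi_p)=\pm\,\mathrm{LJ}\bigl(\mathrm{Jac}_P(\pi_p)\otimes\delta_P^{-1/2}\bigr).$$
Here $P$ is one of the two opposite parabolics defined by $\nu_b$, $\mathrm{Jac}_P$ is the normalized Jacquet functor, and $\mathrm{LJ}$ is the Jacquet–Langlands map to $J$. The sign depends only on $b$. The map $\mathrm{LJ}$ preserves central characters.

**(K2)** Let $\pi_f$ occur in $H^*(\mathrm{Sh},\overline{\mathbb Q}_\ell)$. It occurs in degrees of only one parity [Ko]. It has a base change to the discrete spectrum of $\mathrm{GL}_N/F$, compatible at $w$ [HT, Chapter VI; Fa, Appendix A]. In particular $\pi^p$ determines $\pi_w$.

The associated Galois representation $\rho_\pi$ is de Rham at $w$, with Hodge–Tate weights $0,\dots,N-1$ for every embedding. Its Weil–Deligne representation agrees, up to semisimplification, with $\mathrm{rec}(\pi_w|\det|^{(1-N)/2})$ [CH, Car].

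**(K3)** Some such $\pi_f$ has $\pi_p$ equal to a twist of the Steinberg representation. This follows from the Plancherel density theorem [S2], since these twists have positive Plancherel measure.

The central characters of the $\pi_f$ in (K2) have finite order, because they are trivial on the identity component of the archimedean centre.

Theorem C and (K1) give an automorphic form of the control theorem:
$$[\Pi(\xi)^\vee]=(-1)^d\bigl(\mathrm{Red}_b\,H(\mathrm{Sh},\mathcal L_\xi)\bigr)^{\rm ord}.\tag{8.1}$$

### Proof of Theorem D

Take $\xi$ trivial, so that $a=0$.

(1) Choose $\pi_f$ as in (K3). The normalized Jacquet module of Steinberg is the Steinberg representation of the Levi twisted by $\delta_P^{1/2}$. So $\mathrm{Red}_b(\pi_p)$ is, up to sign, the Steinberg representation of $J$ twisted by a character of finite order. The element $z$ acts on it by a root of unity.

By (K2), $\pi_f$ has nonzero coefficient in the alternating sum. Any other constituent with the same $\pi^p$ differs from it only in the character of $\mathbb Q_p^\times$, and $\mathrm{Red}_b$ retains that character. So there is no cancellation in (8.1), and $\Pi(1)\ne0$.

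(2) The module $H^d_c(X_K,W)$ is free, with reduction $H^d_c(X_K,k)$ and generic fibre $(\Pi(1)^\vee)^{KK^p}$. By the Deligne–Serre lifting lemma and (8.1), the eigensystem lifts to some $\pi_f$ with $\mathrm{Red}_b(\pi_p)^{\rm ord}\ne0$.

Order the blocks so that $P$ is upper triangular. Then $z$ has components $p^{a_1},\dots,p^{a_t}$ in the blocks, with the $a_i$ strictly monotone. There is a constituent $\tau_1\otimes\dots\otimes\tau_t$ of $\mathrm{Jac}_P(\pi_w)$ on whose twist by $\delta_P^{-1/2}$ this element acts by a $p$-adic unit.

Normalize the valuation $v$ so that the size of the residue field of $F_w$ has valuation $1$. Let $s_i$ be the valuation of the central character of $\tau_i$ at $p$. It is the sum of the Frobenius slopes of $\mathrm{rec}(\tau_i)$. Put
$$n_i=N_1+\dots+N_i,\qquad e_i=s_1+\dots+s_i+\frac{n_i(N-n_i)}2.$$
Then $e_t=0$, since the central character has finite order. Using the formula for $\delta_P$ and summing by parts, the unit condition becomes
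$$\sum_{i=1}^{t-1}(a_i-a_{i+1})\,e_i=0.\tag{8.2}$$

By (K2) and weak admissibility, the sum of any $j$ slopes of $\mathrm{rec}(\pi_w)$ is at least $-j(N-j)/2$. So every $e_i\ge0$. The differences $a_i-a_{i+1}$ are nonzero and have the same sign, so (8.2) forces every $e_i=0$.

The Newton polygon of $\rho_\pi|_{G_{F_w}}$ therefore meets its Hodge polygon at each $n_i$. These points are vertices of the Hodge polygon, hence also of the Newton polygon.

The part of $D_{\rm pst}(\rho_\pi|_{G_{F_w}})$ with the $n_i$ smallest slopes is stable under Frobenius, monodromy and descent data. Its Newton number equals the least possible Hodge number in that rank, so it is weakly admissible. These subobjects give the required flag of Galois subrepresentations. ∎
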